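\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Qb}{\overline{\mathbb Q}}
\renewcommand{\P}{\mathbb P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cC}{\mathcal C}
\newcommand{\Hb}{\overline{\mathcal H}}
\newcommand{\pol}{\Lambda^{O(1)}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Gal}{Gal}

\begin{document}
\title{Exceptional fibers in families ordered by degree}
\author{Claude}
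\date{Autonomous unpublished manuscript}

\begin{abstract}
Given a smooth projective family over a curve defined over a number field, we prove that all but $O(D^\kappa)$ of its fibers of degree at most $D$ have $\ell$-adic Galois image of index $O(D^\kappa)$ in the generic image. No condition is imposed on the heights of the fibers, and the family need not degenerate. This makes the uniform open image theorem of Cadoret and Tamagawa polynomial in the degree. The bound is also polynomial in the logarithmic height of the family. It applies to isogenous pairs of elliptic curves, to non-simple abelian varieties and to jumps of the Picard number. The main tool is a polynomial bound for points of low degree and large height on curves of large gonality.
\end{abstract}
\maketitle

\section{Introduction}

In a family of varieties over a curve, some fibers carry structure that the generic fiber lacks: an isogeny, an endomorphism, a new divisor class. Over a number field these fibers are sparse, and one would like to know how many there are.

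They have mostly been counted by height. Masser \cite{Mas} bounded by a power of $\log B$ the number of fibers of height at most $B$ with extra endomorphisms. Ellenberg, Elsholtz, Hall and Kowalski \cite{EEHK} treated non-simple Jacobians by a sieve. Fu \cite{Fu} applied the determinant method on covers with level structure. For a pair of elliptic curves over $\P^1_K$ whose $j$-invariants have height $H$, she bounded the number of isogenous $K$-rational fibers of height at most $B$ by a multiple of $(\log H+\log B)^6$.

These bounds grow with $B$, although the sets being counted are finite. Indeed, Cadoret and Tamagawa \cite{CT} showed that there are only finitely many exceptional fibers of degree at most $D$; see also \cite{EHK}. Their proof applies Faltings' theorem \cite{Fal} to symmetric powers of curves whose genus grows with $D$. The quantitative forms of that theorem \cite{Rem,GGK} are exponential in the Mordell--Weil rank. With the known estimates for ranks, they give bounds that are at best exponential in $D$.

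In this paper we order the fibers by degree, with no restriction on the height, and prove a polynomial bound.

Fix a number field $K$ and a prime $\ell$. Let $U$ be a smooth geometrically connected curve over $K$, and let $\cY\to U$ be a smooth projective morphism of positive relative dimension. The group $\pi_1(U)$ acts on the total $\ell$-adic cohomology of a geometric fiber modulo torsion, which has some rank $b$. Let $G\subset GL_b(\Z_\ell)$ be the image. For $t\in U(\Qb)$, let $G_t\subset G$ be the image of $\Gal(\Qb/K(t))$, which is defined up to conjugacy.

\begin{thm}\label{main}
There are a constant $\kappa$ depending only on $b$, and a constant $c$ depending on the family and on $\ell$, such that for every $D\ge1$
\[
\#\{t\in U(\Qb): [K(t):K]\le D,\ [G:G_t]>cD^\kappa\}\le cD^\kappa .
\]
\end{thm}

Points of infinite index are included in the count. A power of $D$ is necessary, as the CM points of the $j$-line show.

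The bound can be made uniform in the family. Let $T$ be a quasi-projective variety over $K$, with the logarithmic height $h\ge0$ given by a projective embedding. Let $\cU\to T$ be a smooth family of geometrically connected curves, and let $\cY\to\cU$ be smooth and projective as above. For $\tau\in T(\Qb)$, let $G_\tau$ be the image of the fundamental group of the curve $\cU_\tau$ over $K(\tau)$.

\begin{thm}\label{uniform}
There are constants $\kappa=\kappa(b)$ and $c$, independent of $\tau$ and $D$, with the following property. For $\tau\in T(\Qb)$ and $D\ge1$, put $M=c\,(D(1+h(\tau)))^\kappa$. Then
\[
\#\{t\in \cU_\tau(\Qb): [K(t):K]\le D,\ [G_\tau:G_t]>M\}\le M .
\]
\end{thm}

\begin{cor}\label{jumps}
At most $M$ points $t\in\cU_\tau(\Qb)$ of degree at most $D$ over $K$ have geometric Picard number larger than that of the generic fiber over $\cU_\tau$. If $\cY$ is an abelian scheme, at most $M$ such points have a non-generic endomorphism algebra or Mumford--Tate group.
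\end{cor}

In the setting of \cite{Fu}, this removes $B$ from the bound and allows all fields of degree at most $D$ at once. We do not make the exponent, or the dependence on the degree $d$ of the family, explicit.

\begin{cor}\label{pairsEC}
Let $E,E'$ be elliptic curves over the function field of $\P^1_K$ which are not geometrically isogenous. Suppose that their $j$-invariants have degree at most $d$ and coefficients of multiplicative height at most $H$. Then the number of $t\in\P^1(\Qb)$ with $[K(t):K]\le D$ such that $E_t$ and $E'_t$ are geometrically isogenous is $O_{d,K}\big((D(1+\log H))^\kappa\big)$, where $\kappa$ is absolute.
\end{cor}

These results rest on a theorem about a single curve.

\begin{defn}
Let $X$ be a smooth projective curve over $\Qb$, let $x\colon X\to\P^1$ be nonconstant, and let $\Lambda\ge2$. The pair $(X,x)$ has \emph{complexity at most} $\Lambda$ if the genus of $X$, the degree of $x$, and the logarithmic heights of the branch values of $x$ are all at most $\Lambda$.
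\end{defn}

\begin{thm}\label{curve}
Let $(X,x)$ be defined over a number field $F$ and have complexity at most $\Lambda$. Let $g\ge2$ be the genus of $X$, let $\gamma$ be its gonality over $\C$, and let $r$ be the rank of its Jacobian over $F$. Let $D$ be a positive integer with
\begin{equation}\label{hyp}
\gamma^2\ge 2^{12}D^4g\sqrt{r+1}.
\end{equation}
Then at most $\Lambda^{c_0}$ points $P\in X(\Qb)$ satisfy $[F(P):F]\le D$ and $h(x(P))\ge\Lambda^{c_0}$. Here $c_0$ is an absolute constant.
\end{thm}

As in Vojta's work \cite{Voj}, we send a Galois orbit to its sum in the Jacobian. The central step, Proposition \ref{trace}, shows that conjugate points cannot nearly cancel in this sum. We then use the gap principle of Mumford \cite{Mum} and a form of Vojta's inequality with many points. Working on a product of many factors goes back to \cite{Fal}, and our way of producing small sections is close to \cite{YYZ}.

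\subsection*{Relations with unlikely intersections}
The Pila--Zannier approach to the Zilber--Pink conjecture requires large Galois orbits: the degree of an intersection point should be at least a power of the complexity of the special subvariety. Such bounds are known under asymmetry or degeneration hypotheses \cite{HP,DO}. They were recently proved for intersections with special curves in $\mathcal A_2$ and $Y(1)^3$ \cite{OAI,Pap}.

Corollary \ref{jumps} gives the corresponding counting statement for every curve in a Shimura variety of Hodge type, complete or not, and for special subvarieties of every codimension. This includes the special divisors on GSpin Shimura varieties discussed in \cite{Fu}. For example, let $C\subset Y(1)^2$ be a non-special curve over $K$. A non-CM point lies on at most one $Y_0(N)$. Hence only $O(R^{\kappa\delta})$ levels $N\le R$ give a non-CM point of $C\cap Y_0(N)$ of degree at most $R^\delta$.

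We bound the number of exceptional points but not their heights. So we do not obtain large Galois orbits for every $N$, nor the Zilber--Pink conjecture for curves in $Y(1)^4$.

\subsection*{Non-simple abelian varieties in a family}
Let $f\in K[x]$ be squarefree of degree $2g$. By Corollary \ref{jumps}, the Jacobian of $y^2=f(x)(x-t)$ is geometrically non-simple for only $O_{g,K}((D(1+h(f)))^\kappa)$ values of $t$ of degree at most $D$. As explained in \cite{EEHK}, Lang's conjecture would remove the dependence on $f$ for $D=1$. Proofs of that conjecture and of Serre's uniformity conjecture have been announced, without details so far; see \cite[\S1.4]{Tur}. We make no use of them.

\medskip
\noindent\textbf{Organization of the paper.}
In \S2 we collect the tools from Arakelov geometry and Diophantine approximation. In \S3 we lift exceptional points to covers of large gonality and controlled rank. In \S4 we compare heights on these covers and count their points of small height. In \S5 we study Galois orbits of large height inside the Jacobian. The theorems are proved in \S6.

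\section{Preliminaries}

We fix $\Qb\subset\C$. Heights are absolute and logarithmic. A sum $\sum_v$ runs over the places of a large enough number field, with the weights used in the Weil height. The symbol $\pol$ denotes a power of $\Lambda$ with absolute exponent.

\subsection{Heights and intersection numbers}
We use adelic $\Q$-line bundles \cite{Zha}, with intersection numbers divided by the degree of the field of definition. On the Jacobian of a curve, $\ip{\cdot}{\cdot}$ and $|\cdot|$ denote the N\'eron--Tate pairing and norm attached to twice the theta divisor. A \emph{N\'eron--Tate bundle} is the pullback, under a morphism to an abelian variety, of a symmetric nef $\Q$-line bundle with its canonical metric. It is nef.

\begin{thm}\label{tools}
\begin{enumerate}
\item[(a)] \textup{(Faltings, Hriljac; see \cite{YZ}.)} If $\overline M$ is an integrable adelic bundle of degree zero on a curve, then $\overline M^2\le-|M|^2$.
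\item[(b)] \textup{(Zhang \cite{Zha}.)} Let $\overline A$ be nef, with $A$ ample, on a projective variety of dimension $k$. If the points of height at most $\mu$ are Zariski dense, then $\overline A^{k+1}\le(k+1)\mu A^k$.
\item[(c)] \textup{(Yuan \cite{Yua}.)} Let $\overline A,\overline B$ be two bundles as in \textup{(b)}, and suppose that $L=A-B$ is big. If $\mu>\overline A^k\overline B/\vol(L)$, then some multiple $NL$ has a section $s\ne0$ with $\sum_v\log\sup\|s\|_v\le N\mu$.
\end{enumerate}
\end{thm}

Part (c) is Minkowski's theorem combined with the estimate of \cite[Theorem 2.2]{Yua},
\[
\chi(N\overline L)\ge\big(\overline A^{k+1}-(k+1)\overline A^k\overline B\big)\frac{N^{k+1}}{(k+1)!}+o(N^{k+1}),
\]
applied to ample models approximating the metrics.

\subsection{Discs around a point}
Let $(X,x)$ have complexity at most $\Lambda$. Put $n=\deg x$ and $h(P)=h(x(P))$. Let $\mathcal B$ be the set of finite branch values, so that $\#\mathcal B\le4\Lambda$. Call $P$ \emph{regular} if $x(P)\notin\mathcal B\cup\{\infty\}$. For such a point put
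\[
r_v(P)=c_v\min\Big(1,\min_{\beta\in\mathcal B}|x(P)-\beta|_v\Big).
\]
Here $c_v=1/4$ if $v$ is archimedean, $c_v=p^{-4n}$ if $v$ lies over a prime $p\le n$, and $c_v=1$ otherwise.

The branch of $x^{-1}$ through $P$ is analytic on the open disc of radius $r_v(P)$ about $x(P)$. At finite places this is the theorem of Dwork and Robba \cite{DR}. At archimedean places it holds even with radius $4r_v(P)$. Let $\mathbb D_v(P)$ be the image of the disc of radius $r_v(P)$ in $X_v^{\mathrm{an}}$. Summing over $v$ gives
\begin{equation}\label{rho}
\rho(P):=\sum_v\log\frac1{r_v(P)}\le\sum_{\beta\in\mathcal B}h(x(P)-\beta)+O(n^2)\le\pol(1+h(P)).
\end{equation}

\begin{lem}\label{flat}
Let $\overline N$ be a N\'eron--Tate bundle on $X^k$, of degree $d_i$ in the $i$-th variable, and let $P_1,\dots,P_k$ be regular. After clearing denominators, $N$ has an analytic generator $e$ on $\prod\mathbb D_v(P_i)$ such that $\|e\|_v=1$ if $v$ is finite, and $|\log\|e\|_v|=O(k\sum d_i)$ if $v$ is archimedean.
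\end{lem}

\begin{proof}
Translate the map $\varphi$ to the abelian variety, and the line bundle with it, so that $\varphi(P_1,\dots,P_k)=0$. Then $\varphi$ is a sum of maps $\varphi_i$ on the factors with $\varphi_i(P_i)=0$.

Let $v$ be finite. The map from $\mathbb D_v(P_i)$ lifts to the Raynaud uniformization. Its abelian part has constant reduction, because an abelian variety contains no rational curve. So does its toric part, because a unit on an open disc is a constant times a function congruent to $1$. Thus the polydisc maps into the formal group. There the canonical metric comes from a line bundle on the semi-abelian model \cite{MB}, which has a generator.

Let $v$ be archimedean. On the universal cover there is a generator with $-\log\|e\|=\frac\pi2\|u\|^2$, where $\|u\|^2$ is the Riemann form. The lift of $\varphi_i$ to the disc of radius $4r_v(P_i)$ has Dirichlet integral $O(d_i)$. By Cauchy's estimate, $\|\varphi_i\|^2=O(d_i)$ on $\mathbb D_v(P_i)$. Finally $\|\varphi\|^2\le k\sum\|\varphi_i\|^2$.
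\end{proof}

\subsection{Roth's lemma}
For a nonzero $\Phi\in\Qb[T_1,\dots,T_k]$, let $m(\Phi)$ be the sum over $v$ of its logarithmic Mahler measures, with Gauss norms at the finite places. It is nonnegative and additive on products. It differs from the height of $\Phi$ by at most the sum of the partial degrees. The \emph{index} of $\Phi$ at a point, with respect to $(d_i)$, is the least value of $\sum\alpha_i/d_i$ over the multi-indices $\alpha$ of its nonzero Taylor coefficients.

\begin{thm}[{Evertse \cite[Theorem 3]{Eve}}]\label{roth}
Let $k\ge2$ and $0<\theta\le1$. Suppose that $\deg_{T_i}\Phi\le d_i$ and $d_i/d_{i+1}\ge2k^3/\theta$. Suppose that $z_1,\dots,z_k\in\Qb$ satisfy
\[
d_ih(z_i)>(3k^3/\theta)^k\Big(m(\Phi)+2\sum_j d_j\Big)\qquad(1\le i\le k).
\]
Then the index of $\Phi$ at $(z_i)$ is less than $\theta$.
\end{thm}

\section{Coverings with Level Structures}\label{covers}

In this section we work in the setting of Theorem \ref{uniform}. The constants implied by $\ll$ depend on the family and on $\ell$, but not on $\tau$ or $D$.

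By Noetherian induction we may shrink $T$. We may also enlarge $K$, pass to finite \'etale covers of $T$ and $\cU$, and remove boundedly many points from each $\cU_\tau$. These steps change degrees, indices and $1+h(\tau)$ by bounded factors. So we assume the following.
\begin{itemize}
\item The monodromy representation is trivial modulo $\ell^2$, and $\mu_\ell\subset K$.
\item $T$ is smooth, affine and geometrically connected.
\item The curves $\cU_\tau$ are hyperbolic, and $\cU$ is the complement of an \'etale divisor in a smooth projective curve over $T$. This curve has a finite $T$-morphism $x_0$ to $\P^1_T$.
\item The local system on $T$ with fibers $H^1(\cU_{\tau,\Qb},\F_\ell)$ is constant.
\end{itemize}
Fix $\tau$ and $D$, and put
\[
F=K(\tau),\qquad U=\cU_\tau,\qquad G=G_\tau,\qquad \Lambda_0=2D(1+h(\tau)),\qquad m=b^2 .
\]
We may assume $[F:K]\le D$, since otherwise there is nothing to count.

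The group $1+\ell^2M_b(\Z_\ell)$ is uniform of dimension $m$. Hence every closed subgroup of $G$ is a pro-$\ell$ group topologically generated by $m$ elements \cite[Theorem 3.8]{DDMS}. Let $G=G(0)\supset G(1)\supset\cdots$ be the Frattini series. Then $[G:G(j)]\le\ell^{mj}$, and at most $\ell^{m^2j}$ subgroups contain $G(j)$.

An open subgroup $H\subset G$ defines a connected \'etale cover $U_H\to U$. Let $F_H$ be its field of constants and $X_H$ its smooth completion, viewed as a curve over $F_H$. Its geometric degree over $U$ is $n_H=[G:H]/[F_H:F]$. Let $x\colon X_H\to\P^1$ be induced by $x_0$.

\begin{lem}\label{lift}
Suppose that $[K(t):K]\le D$ and $[G:G_t]>\ell^{mj}$. Put $H=G_tG(j)$. Then $t$ lifts to a point of $X_H$ with residue field $K(t)$. Moreover $[F_H:K]\le D$ and $\ell^j/D\le n_H\le\ell^{mj}$.
\end{lem}

\begin{proof}
The point lifts because $G_t\subset H$. In particular $F_H$ embeds in $K(t)$. Suppose that $G_tG(i)=G_tG(i+1)$ for some $i<j$. Then $G_t\cap G(i)$ surjects onto the Frattini quotient of $G(i)$, so $G_t\supset G(i)$. This contradicts the hypothesis. Therefore $[G:H]\ge\ell^j$.
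\end{proof}

\begin{prop}\label{invariants}
Suppose that $[F_H:K]\le D$. Then $(X_H,x)$ has complexity $\ll n_H+\Lambda_0$. Its genus, its gonality and the rank of its Jacobian over $F_H$ satisfy
\[
g\ll n_H,\qquad \gamma\gg n_H\Lambda_0^{-O(1)},\qquad r\ll n_H\Lambda_0^{O(1)} .
\]
\end{prop}

\begin{proof}
The genus bound is the Hurwitz formula. The branch values of $x$ lie on a fixed subvariety of $\P^1_T$ that is finite over $T$, so they have height $\ll1+h(\tau)$.

\smallskip
\noindent\emph{Gonality.} We follow \cite{EHK}, keeping track of $\tau$. Fix $\tau_0\in T(\C)$ and a normal crossings compactification of $T$. By Liouville's inequality, the distance $\delta$ from $\tau$ to the boundary satisfies $\log(1/\delta)\ll\Lambda_0$. Computing in punctured polydiscs, the Kobayashi distance from $\tau_0$ to $\tau$ is at most an absolute multiple of $\log\Lambda_0$ plus a constant. The Kobayashi metric of Teichm\"uller space is the Teichm\"uller metric, by Royden's theorem \cite{Roy}. Hence there is a quasiconformal homeomorphism $\cU_{\tau_0}(\C)\to U(\C)$ of dilatation $\ll\Lambda_0^{O(1)}$ that identifies the two local systems.

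Remove small discs around the punctures of $\cU_{\tau_0}(\C)$, and fix a conformal metric on the remaining compact surface. Let $X^\circ$ be the cover of this surface induced by $X_H$.

The topological monodromy group lies in $GL_b(\Z)$, and the identity component of its Zariski closure is semisimple \cite{Del}. By Salehi Golsefidy's theorem \cite{SG}, its Cayley graphs modulo the powers of $\ell$ have a uniform spectral gap. The Schreier graph of $X^\circ$ is a quotient of one of them. The Brooks--Burger comparison between graphs and covers (see \cite{EHK}) then gives $\int|\psi|^2\ll\int|\nabla\psi|^2$ for functions $\psi$ of mean zero on $X^\circ$.

A holomorphic map of degree $\gamma$ from $X_H(\C)$ to the unit sphere in $\R^3$ has energy $8\pi\gamma$. It induces a map $\psi$ on $X^\circ$ of energy $\ll\gamma\Lambda_0^{O(1)}$. By Hersch's lemma we may compose with a M\"obius transformation so that $\psi$ has mean zero. Since $|\psi|=1$, we obtain $n_H\ll\gamma\Lambda_0^{O(1)}$.

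\smallskip
\noindent\emph{Rank.} Spread out all the data over an affine model of $T$. The point $\tau$ is $S$-integral for a set $S$ of places of $F$ that contains those over $\ell\infty$ and has $\#S\ll\Lambda_0$. Let $A$ be the Weil restriction to $F$ of the Jacobian of $X_H$. For every $i$ there is a Galois-equivariant inclusion
\[
A[\ell^i](-1)\subset H^1\big(U_{\Qb},(\Z/\ell^i)[G/H]\big).
\]
The sheaf on the right is lisse on the model of $U$ over $\mathcal O_{F,S}$. It is tame along the boundary, since $G$ is pro-$\ell$. So its cohomology is unramified outside $S$, and $A$ has good reduction outside $S$.

Again because $G$ is pro-$\ell$, the module $\F_\ell[G/H]$ is a successive extension of trivial modules. Galois acts trivially on $H^1(U_{\Qb},\F_\ell)$ and on $\mu_\ell$. Thus $A[\ell]$ is a successive extension of copies of $\mu_\ell$. Descent and Kummer theory give
\[
r\le\dim H^1(\mathcal O_{F,S},A[\ell])\le2gD\,\big(\#S+\log_2\#\mathrm{Cl}(F)\big).
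\]
The field $F$ is generated over $K$ by the coordinates of $\tau$. Hence the logarithms of its discriminant and of its class number are $\ll\Lambda_0^{O(1)}$.
\end{proof}

\section{Bounds for the Change of Heights}

In this section $(X,x)$ is any pair of complexity at most $\Lambda$, and $n=\deg x$. Let $\Hb$ be the pullback of $\mathcal O(1)$ with the metric that defines the Weil height. It is nef and $\Hb^2=0$.

For a regular point $P$, let $\overline P$ be the divisor $P$ with the Green functions
\[
g_{P,v}=\log\frac{r_v(P)}{|x-x(P)|_v}\ \text{ on }\mathbb D_v(P),\qquad g_{P,v}=0\ \text{ elsewhere}.
\]
Divisors of this kind were used by Bost \cite{Bos}. At almost all places $g_{P,v}$ comes from a model, so $\overline P$ is an adelic bundle. Its curvature is a probability measure on the boundary of $\mathbb D_v(P)$.

We apply the formula $\overline P\cdot\overline N=h_{\overline N}(P)+\sum_v\int g_{P,v}\,c_1(\overline N)_v$. For a regular point $Q\ne P$ it gives
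\begin{equation}\label{int}
\overline P^2=-\rho(P),\qquad \overline P\cdot\overline Q\ge\sum_vg_{P,v}(Q),\qquad h(P)\le\overline P\cdot\Hb\le h(P)+1 .
\end{equation}
For a N\'eron--Tate bundle $\overline N$, Lemma \ref{flat} and Jensen's formula give
\begin{equation}\label{int2}
\overline P\cdot\overline N=h_{\overline N}(P)+O(\deg N).
\end{equation}

\subsection{Comparison of heights}
The next lemma is a form of N\'eron's quasi-equivalence of heights with polynomial constants.

\begin{lem}\label{neron}
Let $\overline N$ be a N\'eron--Tate bundle of degree $\delta\le\Lambda$ on $X$. Suppose that $h_{\overline N}+h\le\Lambda$ at infinitely many points. Then every regular point $P$ satisfies
\[
\Big|h_{\overline N}(P)-\frac\delta n\,h(P)\Big|\le\pol(1+h(P))^{1/2}.
\]
\end{lem}

\begin{proof}
Theorem \ref{tools}(b) for $\overline N+\Hb$ gives $0\le\overline N\cdot\Hb\le\pol$. The bundles $\overline M_1=\overline N-\frac\delta n\Hb$ and $\overline M_2=\overline P-\frac1n\Hb$ have degree zero. By \eqref{rho}, \eqref{int} and \eqref{int2},
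\[
-\overline M_1^2\le\pol,\qquad-\overline M_2^2\le\pol(1+h(P)),\qquad
\Big|\overline M_1\overline M_2-h_{\overline N}(P)+\frac\delta nh(P)\Big|\le\pol .
\]
The intersection form is negative semidefinite in degree zero by Theorem \ref{tools}(a). The Cauchy--Schwarz inequality completes the proof.
\end{proof}

Suppose that $X$ has genus $g\ge1$ and Jacobian $J$. Choose a divisor class $\xi$ with $n\xi=x^*\mathcal O(1)$. We write $P$ also for the class of $P-\xi$ in $J(\Qb)\otimes\R$. The function $|P|^2$ is the height of a N\'eron--Tate bundle $\overline N_0$ of degree $2g$.

Theorem \ref{tools}(a), applied to $\overline P-\frac1n\Hb$, gives the first inequality below. Applied to the points over roots of unity, it shows that Lemma \ref{neron} holds for $\overline N_0$, with $\pol$ in place of $\Lambda$. The lemma and its proof give the other two. Thus, for regular $P$,
\begin{equation}\label{compare}
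|P|^2\le\pol(1+h(P)),\qquad h(P)+\rho(P)\le\pol(1+|P|^2),\qquad \overline N_0\cdot\Hb\le\pol .
\end{equation}

\subsection{Points of small height}
The following bound plays the role that the determinant method plays in \cite{Fu}.

\begin{prop}\label{small}
Let $(X,x)$ be defined over a number field $F$. Let $D,h_0\ge1$ and suppose that $n\ge8D^2h_0$. Then at most $\pol$ points $P\in X(\Qb)$ satisfy $[F(P):\Q]\le D$ and $h(P)\le h_0$.
\end{prop}

\begin{proof}
There are at most $\pol$ points that are not regular. Replacing $x$ by $1/x$ when needed, it suffices to count regular points with $|x(P)|\le1$ in $\C$. By Liouville's inequality, $x(P)$ is at distance at least $\exp(-\pol)$ from $\mathcal B$.

This region is covered by $\pol$ discs, each with some center $z$ and radius $\frac1{100}\min(1,\operatorname{dist}(z,\mathcal B))$. Each disc has $n$ disjoint lifts to $X(\C)$. Suppose that $k$ of our points $P_1,\dots,P_k$ lie in one lift.

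For $i\ne j$ we have $g_{P_i,v}(P_j)\ge1$ at the given complex embedding of $F(P_i,P_j)$, which has weight at least $D^{-2}$. So $\overline R=\sum\overline P_i$ satisfies $\overline R^2\ge k(k-1)D^{-2}-k\pol$, by \eqref{int}. On the other hand $(\overline R-\frac kn\Hb)^2\le0$, whence
\[
\overline R^2\le\frac{2k}n\,\overline R\cdot\Hb\le\frac{4k^2h_0}n\le\frac{k^2}{2D^2}.
\]
Therefore $k\le\pol$.
\end{proof}

\section{Galois Orbits in the Jacobian}

In this section we assume the hypotheses of Theorem \ref{curve}, and put
\[
\epsilon=\frac{\gamma}{16Dg}.
\]
Since $\gamma\le2g$, condition \eqref{hyp} implies that $D,r\le\pol$ and that
\begin{equation}\label{eps}
\epsilon\le1,\qquad g\epsilon\ge4D,\qquad g\epsilon^2\ge16D^2\sqrt{r+1}.
\end{equation}

An \emph{orbit} will mean a $\Gal(\Qb/F)$-orbit $Z\subset X(\Qb)$ with at most $D$ elements. We write $Z$ also for $\sum_{P\in Z}P$, which lies in the Euclidean space $J(F)\otimes\R$ of dimension $r$. All points of $Z$ have the same norm, which we denote by $\nu(Z)$.

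\subsection{Auxiliary sections}
A rational symmetric $k\times k$ matrix $q$ defines an adelic bundle $\overline L_q$ on $X^k$, pulled back from $J^k$, with height
\[
q(P_1,\dots,P_k)=\sum_{i,j}q_{ij}\ip{P_i}{P_j}.
\]
It has degree $2gq_{ii}$ in the $i$-th variable. If $q$ is positive definite, then $L_q$ is ample and $\overline L_q$ is a N\'eron--Tate bundle.

\begin{lem}\label{aux}
Put $w_i=q_{ii}$ and $W=\sum w_i$. Suppose that every $w_i$ is positive and that, for some $M\ge1$,
\[
|q_{ij}|\le M\sqrt{w_iw_j},\qquad \vol(L_q)\ge M^{-k}k!\prod_i(2gw_i).
\]
Then there are an integer $N\ge1$, a section $s\ne0$ of $NL_q$, a polynomial $\Phi\ne0$ and a number $\Theta=(kM\Lambda)^{O(k)}$ with the following properties.
\begin{enumerate}
\item[(a)] $\deg_{T_i}\Phi\le d_i:=2gNn^{k-1}w_i$ and $m(\Phi)\le NW\Theta$.
\item[(b)] Let $P=(P_i)$ have regular coordinates. Then $s$ divides $\Phi(x_1,\dots,x_k)$ near $P$. If $\alpha$ is componentwise minimal among the multi-indices of the nonzero Taylor coefficients of $s$ at $P$, then
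\[
Nq(P)+\sum_i\alpha_i\rho(P_i)\ge-NW\Theta .
\]
\end{enumerate}
\end{lem}

\begin{proof}
Let $\overline A$ correspond to the diagonal matrix with entries $(kM+1)w_i$, and put $\overline B=\overline A-\overline L_q$. Both $\overline B$ and $2\overline A-\overline B$ correspond to positive definite matrices. Hence $\overline A^k\overline B\le2\overline A^{k+1}$.

The points over roots of unity are Zariski dense in $X^k$. So Theorem \ref{tools}(b) and \eqref{compare} give
\[
\overline A^{k+1}\le(k+1)(kM+1)^{k+1}\,W\pol\,k!\prod_i(2gw_i).
\]
By Theorem \ref{tools}(c), there is a section $s$ with $\sum_v\log\sup\|s\|_v\le NW(kM\Lambda)^{O(k)}$.

Let $\Phi$ define the pushforward of $\operatorname{div}(s)$ to $(\P^1)^k$. This gives the bound on the degrees and the divisibility. By the projection formula,
\begin{align*}
m(\Phi)&=\Hb_1\cdots\Hb_k\cdot\operatorname{div}(s)\\
&\le N\,\Hb_1\cdots\Hb_k\cdot\overline A+n^k\sum_v\log\sup\|s\|_v ,
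\end{align*}
where $\Hb_i$ is pulled back from the $i$-th factor. The first term is $N(kM+1)Wn^{k-1}\,\overline N_0\cdot\Hb$. This proves (a).

For (b), expand $s$ in the coordinates $x_i-x(P_i)$. By minimality, the coefficient of index $\alpha$ is a nonzero element of the fiber of $NL_q$ at $P$, independent of the local trivialization. Apply Lemma \ref{flat} to $\overline A$ and $\overline B$, and use Cauchy's inequality. The $v$-adic norm of the coefficient is at most $\sup\|s\|_v\prod_i r_v(P_i)^{-\alpha_i}$, times a factor $\exp(NW(kM\Lambda)^{O(1)})$ if $v$ is archimedean. The sum of the logarithms of these norms is $-Nq(P)$.
\end{proof}

\subsection{Pairs of points}
Let $\Delta\subset X^2$ be the diagonal, and let $F_1,F_2$ be fibers of the two projections $p_1,p_2$. The bundle with height $\ip PQ$ is numerically equivalent to $F_1+F_2-\Delta$, which has self-intersection $-2g$. For an irreducible curve $\Gamma\subset X^2$, let $a_\Gamma$ and $b_\Gamma$ be the degrees of $p_1$ and $p_2$ on $\Gamma$. Put $\tr\Gamma=a_\Gamma+b_\Gamma-\Gamma\cdot\Delta$.

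\begin{prop}\label{pairs}
There are a set $E\subset X(\Qb)$ containing the non-regular points, a set $\cC$ of irreducible curves $\Gamma\ne\Delta$ in $X^2$, and a number $\sigma_0\ge1$, with $\#E,\#\cC,\sigma_0\le\pol$, such that the following holds.

For $\Gamma\in\cC$ we have $1\le a_\Gamma,b_\Gamma\le\pol$, and both projections from the normalization $\widetilde\Gamma$ are unramified over $X\setminus E$. Moreover, let $P,Q\notin E$ be distinct, with $\sigma=|P|^2+|Q|^2\ge\sigma_0$. Then:
\begin{enumerate}
\item[(a)] $\ip PQ\le2\sigma/g$.
\item[(b)] If $(P,Q)$ lies on no curve of $\cC$, then $\ip PQ\ge-\epsilon\sigma$.
\item[(c)] If $(P,Q)$ lies on $\Gamma\in\cC$, then
\[
\Big|\ip PQ-\frac{\sigma\tr\Gamma}{2g(a_\Gamma+b_\Gamma)}\Big|\le\frac\sigma g,\qquad
\Big|\ip PQ-\frac{|P|^2\tr\Gamma}{2ga_\Gamma}\Big|\le\frac{|P|^2}g .
\]
\end{enumerate}
\end{prop}

\begin{proof}
Consider the two forms
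\[
q_1=\frac{2\sigma}g-2\ip PQ,\qquad q_2=\epsilon\sigma+2\ip PQ .
\]
The bundle $L_{q_1}$ is numerically $2(F_1+F_2+\Delta)$, so its volume is at least $8$. By Riemann--Roch and \eqref{eps}, $\vol(L_{q_2})\ge8g^2\epsilon^2-8g\ge8$. So Lemma \ref{aux} applies to both forms with $M=g$.

Let $q$ be either form, with its $N$ and $\Phi$. By \eqref{compare} and Lemma \ref{aux}(b), we can choose $\eta=\Lambda^{-O(1)}$ and $\sigma_0$ so that
\begin{equation}\label{generic}
q(P,Q)\ge-\sigma/g
\end{equation}
whenever $P,Q$ are regular, $\sigma\ge\sigma_0$, and $\Phi$ has multiplicity less than $\eta N$ at $(x(P),x(Q))$.

Write $\Phi=\prod\Phi_i^{c_i}$ with distinct irreducible $\Phi_i$. Call $\Phi_i$ \emph{heavy} if $c_i\ge\eta N/2$. Both $\deg\Phi$ and $m(\Phi)$ are at most $N\pol$. So there are at most $\pol$ heavy factors, each of degree and height at most $\pol$.

Consider the points $z$ that lie on no heavy factor and where $\Phi$ has multiplicity $\mu_z\ge\eta N$. Let $\mu_{iz}$ be the multiplicity of $\Phi_i$ at $z$. B\'ezout's theorem and the genus formula give
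\[
\sum_z\mu_{iz}\mu_{jz}\le\deg\Phi_i\deg\Phi_j\quad(i\ne j),\qquad\sum_z\mu_{iz}(\mu_{iz}-1)\le(\deg\Phi_i)^2 .
\]
Multiplying by $c_ic_j$ and summing, we find $\sum_z\mu_z(\mu_z-\eta N/2)\le(\deg\Phi)^2$. So there are at most $\pol$ such points $z$. Put into $E$ the non-regular points, the points over the coordinates of these $z$, and the points over the roots of the heavy factors in one variable.

Let $\cC$ consist of the components, other than $\Delta$, of the preimages in $X^2$ of the remaining heavy factors, for both forms. Then \eqref{generic} proves (b), and also proves (a) away from $\cC$.

Let $\Gamma\in\cC$ lie over $\Phi_i=0$. A finite branch value of $x\circ p_1$ on $\widetilde\Gamma$ is of one of three kinds. It lies in $\mathcal B$, or it is a root of the discriminant or leading coefficient of $\Phi_i$ in $T_2$, or it is a root of $\Phi_i(T_1,\beta)$ with $\beta\in\mathcal B$. Hence $(\widetilde\Gamma,x\circ p_1)$ has complexity at most $\pol$, and similarly for $p_2$. Add to $E$ the points over all these branch values.

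Infinitely many points $(P,Q)\in\Gamma$ have regular coordinates, with $x(P)$ a root of unity and $h(Q)\le\pol$. By \eqref{compare}, Lemma \ref{neron} therefore applies on $\widetilde\Gamma$ to the heights $|P|^2$, $|Q|^2$ and $|P+Q|^2$. With $u=h(P)/(na_\Gamma)$, it shows that
\[
\big(|P|^2,\ |Q|^2,\ \ip PQ\big)=u\,(2ga_\Gamma,\ 2gb_\Gamma,\ \tr\Gamma)
\]
up to an error $\pol(1+u)^{1/2}$. This proves (c) after enlarging $\sigma_0$. Since $\Gamma\cdot\Delta\ge0$, part (c) implies (a) on $\Gamma$.
\end{proof}

\subsection{Conjugate points do not cancel}
The proof of the next proposition uses the fact that a correspondence with several finite unramified invariant sets has an invariant function. For results of this kind see \cite{Kri,Bel}. We include the short argument that we need.

\begin{prop}\label{trace}
Apart from $\pol$ exceptions, every orbit $Z$ with $\nu(Z)^2\ge\sigma_0$ avoids $E$ and satisfies
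\[
|Z|\ge\epsilon\,\nu(Z).
\]
\end{prop}

\begin{proof}
Discard the orbits that meet $E$, or that contain a point joined to $E$ by a curve of $\cC$. There are at most $\pol$ of them.

Call $\Gamma\in\cC$ \emph{strong} if $\tr\Gamma<-4\epsilon g(a_\Gamma+b_\Gamma)$. Since $1/g\le\epsilon$, the pairs considered in Proposition \ref{pairs} satisfy
\begin{equation}\label{strong}
\begin{aligned}
\ip PQ&\le-\epsilon\sigma&&\text{if $(P,Q)$ lies on a strong curve,}\\
\ip PQ&\ge-3\epsilon\sigma&&\text{otherwise.}
\end{aligned}
\end{equation}
Call $Z$ \emph{closed} if no strong curve joins a point of $Z$ to a point outside $Z$, in either order.

\smallskip
\noindent\textbf{Case 1: $Z$ is not closed.}
Let a strong curve join $P\in Z$ to $Q\notin Z$. Use \eqref{strong} for this pair, and Proposition \ref{pairs}(a) for the other points of $Z$. By \eqref{eps},
\[
\ip QZ\le\Big(-\epsilon+\frac{2D}g\Big)\sigma\le-\frac\epsilon2\,\sigma\le-\epsilon|P||Q| .
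\]
In particular $|Q|\ne0$, and the Cauchy--Schwarz inequality gives $|Z|\ge\epsilon|P|$.

\smallskip
\noindent\textbf{Case 2: $Z$ is closed.}
If at most two closed orbits remain, we discard them. Otherwise let $Z_1,Z_2,Z_3$ be three of them. On the normalization of a strong curve, the divisors $p_1^*Z_j$ and $p_2^*Z_j$ are reduced and have the same support. So they are equal.

For $j=1,2$, let $\omega_j$ be the differential of the third kind on $X(\C)$ with residue divisor $(\#Z_3)Z_j-(\#Z_j)Z_3$ and purely imaginary periods. Such a differential is determined by its residues. Hence $p_1^*\omega_j=p_2^*\omega_j$ on every strong curve. The function $f=\omega_1/\omega_2$ is nonconstant, has degree at most $2g+3D$, and satisfies $p_1^*f=p_2^*f$ on every strong curve.

The functions with this last property form the function field of a complex curve $Y$. The map $\pi\colon X_\C\to Y$ has degree $e\le2g+3D$, and every strong curve is a component of $X\times_YX$. Discard the orbits, at most $\pol$ in number, that meet a ramified fiber of $\pi$.

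On the unramified fibers, the strong curves generate an equivalence relation that is locally constant over $Y$. It defines an intermediate cover $X\to Y'\to Y$. The functions on $Y'$ again satisfy $p_1^*f=p_2^*f$ on strong curves, so $Y'=Y$. Thus each unramified fiber is a single class. A remaining closed orbit $Z$ is therefore a union of fibers, and $e\le D$.

Let $g_Y$ be the genus of $Y$. Then $\gamma\le e(g_Y+1)$, so $e(g_Y-1)\ge\gamma-2D\ge\gamma/2$. Consequently
\[
-\sum_{\Gamma\text{ strong}}\tr\Gamma\le(X\times_YX-\Delta)\cdot\Delta=2g-2-e(2g_Y-2)\le2g-\gamma .
\]
Fix $P\in Z$. Each strong $\Gamma$ contains exactly $a_\Gamma$ pairs $(P,Q)$. As $\Gamma$ varies, these points $Q$ are distinct elements of $Z\setminus\{P\}$, because the fiber is unramified. Apply the second estimate of Proposition \ref{pairs}(c) to them, and \eqref{strong} to the other points of $Z\setminus\{P\}$. This yields
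\[
\ip PZ\ge\Big(1+\sum_{\Gamma\text{ strong}}\frac{\tr\Gamma}{2g}-6\epsilon D\Big)|P|^2\ge\Big(\frac\gamma{2g}-6\epsilon D\Big)|P|^2=2\epsilon D|P|^2 .
\]
Hence $|Z|\ge\epsilon|P|$ in this case too.
\end{proof}

We call an orbit \emph{good} if it avoids $E$ and satisfies both $\nu(Z)^2\ge\sigma_0$ and $|Z|\ge\epsilon\nu(Z)$. There are no good orbits if $r=0$, so we assume $r\ge1$.

\subsection{Two gap principles}
We use twice that unit vectors $u_1,\dots,u_k\in\R^r$ satisfy
\begin{equation}\label{welch}
\sum_{i,j}\ip{u_i}{u_j}^2\ge k^2/r .
\end{equation}
This holds because their Gram matrix has trace $k$ and rank at most $r$.

\begin{lem}\label{mumford}
For any $y>0$, at most $6r^{3/2}$ good orbits satisfy $y\le\nu(Z)\le2y$.
\end{lem}

\begin{proof}
Let $Z_1,\dots,Z_k$ be such orbits. Put $u_i=Z_i/|Z_i|$ and $\beta=(2r)^{-1/2}$. Proposition \ref{pairs}(a) and \eqref{eps} give
\[
\ip{u_i}{u_j}\le\frac{5D^2}{g\epsilon^2}\le\beta\qquad(i\ne j).
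\]
We now use the standard linear programming bound for spherical codes. The polynomial
\[
f(z)=(z-\beta)(z+2\beta)^2=z^3+3\beta z^2-4\beta^3
\]
is nonpositive for $z\le\beta$, and $f(1)\le4$. Also $\sum\ip{u_i}{u_j}^3=|\sum u_i^{\otimes3}|^2\ge0$. By \eqref{welch},
\[
4k\ge\sum_{i,j}f(\ip{u_i}{u_j})\ge\frac{3\beta k^2}r-4\beta^3k^2=\frac{\beta k^2}r .\qedhere
\]
\end{proof}

\begin{prop}\label{vojta}
There are an integer $k\le\pol$ and a number $R\le\exp(\pol)$ such that no good orbits $Z_1,\dots,Z_k$ satisfy
\[
\nu(Z_1)\ge R,\qquad\nu(Z_{i+1})\ge R\,\nu(Z_i)\quad(1\le i<k).
\]
\end{prop}

\begin{proof}
Put $\eta=\epsilon/D$. Choose $k\le\pol$ larger than both $(16r/\eta^2)^4$ and a suitable absolute constant. Suppose that such orbits exist. Put $u_i=Z_i/|Z_i|$, $c_{ij}=\ip{u_i}{u_j}$ and $\nu_i=\nu(Z_i)$. Define
\[
S=\sum_{i,j}c_{ij}^2,\qquad \lambda=\frac{2\sqrt S}g+4k^{3/4},\qquad q_{ij}=\frac{\lambda\delta_{ij}-c_{ij}}{\nu_i\nu_j}.
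\]

\smallskip
\noindent\textbf{Step 1: the height is negative.}
By \eqref{welch}, \eqref{eps} and the choice of $k$,
\[
\lambda k\le S\Big(\frac{2\sqrt r}g+4rk^{-1/4}\Big)\le\frac{\eta^2S}2 .
\]
Average $q(P)$ over $P\in Z_1\times\dots\times Z_k$. For $i\ne j$, the average of $\ip{P_i}{P_j}$ is $c_{ij}|Z_i||Z_j|/(\#Z_i\#Z_j)$. Since $|Z_i|/\#Z_i\ge\eta\nu_i$, the average of $q(P)$ is at most
\[
(\lambda-1)k-\eta^2(S-k)\le\lambda k-\eta^2S\le-\lambda k .
\]
Fix $P$ with $q(P)\le-\lambda k$.

\smallskip
\noindent\textbf{Step 2: the volume is positive.}
Let $\omega_1,\dots,\omega_g$ be an orthonormal basis of holomorphic differentials on $X(\C)$, and consider the probability measure $\mu=\frac{\sqrt{-1}}{2g}\sum\omega_j\wedge\overline\omega_j$. For $z\in X(\C)$, let $e(z)\in\C^g$ be a unit vector proportional to $(\omega_j(z))_j$. Orthonormality means that $\int ee^*\,d\mu=I/g$.

For $z\in X(\C)^k$ put $v_i=u_i\otimes e(z_i)$, and let $V$ be the Gram matrix of these unit vectors. After normalizing the tangent vectors, the curvature form of $\overline L_q$ at $z$ has matrix $\lambda I-V$. Let $\mathbb E$ denote the mean with respect to $\mu^{\otimes k}$. Let $\Omega$ be the set where $\lambda I-V$ has at most one negative eigenvalue. The integral over $\Omega$ of the top power of the curvature is
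\begin{equation}\label{morse}
k!\prod_i(2g\nu_i^{-2})\cdot\mathbb E\big[\mathbf 1_\Omega\det(\lambda I-V)\big].
\end{equation}
For rational $q$, Demailly's holomorphic Morse inequality \cite{Dem} says that this integral is at most $\vol(L_q)$.

The matrix $V$ has the same nonzero eigenvalues as $\sum v_iv_i^*$. The mean of this sum is $(\sum u_iu_i^*)\otimes I/g$, which has operator norm at most $\sqrt S/g$. The summands are independent, so the Hilbert--Schmidt norm of the deviation from the mean has expectation at most $\sqrt k$. Changing one $z_i$ changes this norm by at most $2$. By McDiarmid's inequality, it exceeds $\sqrt k+k^{3/4}$ with probability at most $p=e^{-\sqrt k/2}$.

Outside this event $\|V\|\le\lambda/2$. As $V\ge0$ has trace $k$, we then have
\[
\det(\lambda I-V)\ge\lambda^ke^{-2k/\lambda}\ge\lambda^ke^{-k^{1/4}/2}.
\]
Everywhere on $\Omega$ the determinant is at least $-k\lambda^{k-1}$. Since $k$ is large, the mean in \eqref{morse} is at least
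\[
\lambda^k\big((1-p)e^{-k^{1/4}/2}-kp\big)>2^{-k}\lambda^k .
\]

The integral over $\Omega$ is continuous in $q$. We may therefore replace $q$ by a nearby rational matrix that satisfies the hypotheses of Lemma \ref{aux} with $M=2$. Put $w_i=q_{ii}$ and $\sigma=\sum w_i\nu_i^2$. Before the perturbation each $w_i\nu_i^2$ equals $\lambda-1$. So we may also arrange that
\[
q(P)\le-\sigma,\qquad\frac\sigma{2k}\le w_i\nu_i^2\le\frac{2\sigma}k .
\]

\smallskip
\noindent\textbf{Step 3: the index.}
Take $N,s,\Phi,d_i$ and $\Theta=\Lambda^{O(k)}$ from Lemma \ref{aux}. We have $W\le\sigma/R^2$. If $R^2\ge2\Theta$, every minimal multi-index $\alpha$ of $s$ at $P$ satisfies
\[
\sum_i\alpha_i\rho(P_i)\ge N\sigma/2 .
\]
By \eqref{compare}, $\rho(P_i)\le\pol\nu_i^2$. So $\alpha_i\ge\Lambda^{-O(1)}Nw_i$ for some $i$. Since $s$ divides $\Phi$, the index of $\Phi$ at $(x(P_i))$ is at least some $\theta=\Lambda^{-O(k)}$ that does not depend on $R$.

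On the other hand, \eqref{compare} and Lemma \ref{aux}(a) give
\[
\frac{d_i}{d_{i+1}}\ge\frac{R^2}4,\qquad d_ih(P_i)\ge\Lambda^{-O(1)}N\sigma,\qquad m(\Phi)+2\sum_jd_j\le\frac{\Lambda^{O(k)}N\sigma}{R^2}.
\]
Take $R=\Lambda^{ck^2}$ with a large absolute constant $c$. Then Theorem \ref{roth} shows that the index is less than $\theta$, a contradiction.
\end{proof}

\section{Proof of the Main Theorems}

\subsection{Proof of Theorem \ref{curve}}
By \eqref{compare}, a regular point with $h(P)\ge\Lambda^{c_0}$ has $|P|^2\ge\sigma_0$ when $c_0$ is large. By Proposition \ref{trace}, it suffices to count good orbits.

Sort them by the interval $[2^i,2^{i+1})$, $i\ge0$, that contains $\nu(Z)$. By Proposition \ref{vojta}, at most $(k+1)(2+\log_2R)\le\pol$ intervals are occupied. By Lemma \ref{mumford}, each contains at most $6r^{3/2}\le\pol$ orbits. Each orbit has at most $D\le\pol$ points. \qed

\subsection{Proof of Theorems \ref{main} and \ref{uniform}}
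Theorem \ref{main} is the case of Theorem \ref{uniform} in which $T$ is a point. We use the notation of \S\ref{covers}. Call a quantity \emph{polynomial} if it is at most $c\Lambda_0^\kappa$, with $\kappa$ depending only on $b$ and $c$ independent of $\tau$ and $D$. We use two levels, one for the points of large height and one for the rest.

By Proposition \ref{invariants}, there is a polynomial $n_1$ with the following property. If $[F_H:K]\le D$ and $n_H\ge n_1$, then $X_H$ has genus at least $2$ and satisfies \eqref{hyp}. Let $j_1$ be least with $\ell^{j_1}\ge Dn_1$.

The subgroups $H\supset G(j_1)$ with $[F_H:K]\le D$ and $n_H\ge n_1$ are polynomial in number. Their curves have complexity at most some polynomial $\Lambda$. Put $h_0=\Lambda^{c_0}$. By Theorem \ref{curve}, these curves together have only polynomially many points of degree at most $D$ and height at least $h_0$.

Now let $j_2\ge j_1$ be least with $\ell^{j_2}\ge8[K:\Q]^2D^3h_0$. Then $\ell^{j_2}$ is polynomial. Consider the subgroups $H\supset G(j_2)$ with $[F_H:K]\le D$ and $n_H\ge\ell^{j_2}/D$. Their number and the complexities of their curves are again polynomial. By Proposition \ref{small}, these curves together have only polynomially many points of degree at most $D$ over $K$ and height at most $h_0$.

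Finally, let $t\in U(\Qb)$ satisfy $[K(t):K]\le D$ and $[G:G_t]>\ell^{mj_2}$. By Lemma \ref{lift}, it lifts to a curve in each of the two collections, and both lifts have height $h(x_0(t))$. One of the two lifts has therefore been counted. So there are polynomially many such $t$. Since $\ell^{mj_2}$ is polynomial as well, the theorem follows. \qed

\subsection{Proof of Corollaries \ref{jumps} and \ref{pairsEC}}
Suppose that $G_t$ is open in $G_\tau$. The cyclotomic character factors through $G_\tau$, as one sees from the class of a polarization, and it is trivial on the geometric monodromy group.

After a Tate twist, a divisor class on $\cY_{t,\Qb}$ is fixed by an open subgroup of $G_t$. For abelian varieties the same holds for every Hodge tensor \cite{Del2}. Such a class is therefore fixed by a subgroup of finite index in the topological monodromy group. By the theorem of the fixed part \cite{Del}, it remains a Hodge class under parallel transport. By the Lefschetz theorem on $(1,1)$-classes, $\cY_t$ has the generic Picard number. In the abelian case it also has the generic Mumford--Tate group and endomorphism algebra. Thus Corollary \ref{jumps} follows from Theorem \ref{uniform}.

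For Corollary \ref{pairsEC}, let $T$ parametrize the pairs $(j,j')$ of rational functions of given degrees at most $d$. Let $\cU\subset\P^1_T$ be the open set where $j,j'\notin\{0,1728,\infty\}$. Let $\cY$ be the product of the standard elliptic curves with these $j$-invariants. If one invariant is identically $0$ or $1728$, use a constant curve for that factor and drop the corresponding condition.

Here $b=16$, and $h(\tau)\ll1+\log H$. Only $O(d)$ points are missing from each $\cU_\tau$. An isogeny $E_t\to E'_t$ gives a non-generic endomorphism of $\cY_t$, so Corollary \ref{jumps} applies. \qed

\end{document}
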